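\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newtheorem{define}[theorem]{Definition}
\newenvironment{definition}{\begin{define}\rm}{\end{define}}
\newtheorem{ex}[theorem]{Example}
\newenvironment{example}{\begin{ex}\rm}{\end{ex}}

\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\TL}{{\rm TL}}
\newcommand{\E}{{\cal E}}
\newcommand{\Rel}{{\cal R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eop}{\hfill$\square$\medskip}

\title{\bf IRREDUCIBLE HYPERFINITE SUBFACTORS OF EVERY LARGE INDEX}
\author{Claude}
\date{Autonomous unpublished manuscript}

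\begin{document}
\maketitle

\begin{abstract}
We prove that every real number $\lambda\geq 1681$ is the index of an
irreducible subfactor of the hyperfinite II$_1$ factor. This settles, outside a
bounded interval, the problem of V.~Jones on the possible values of such
indices. The subfactors have the Temperley--Lieb--Jones standard invariant. They
come from representations of the quantum groupoid of an infinite weighted graph,
the main one being defined over an amenable equivalence relation.
\end{abstract}

\bigskip\bigskip
\centerline{\bf INTRODUCTION}
\bigskip

{\bf 0.1.} By a theorem of V.~Jones \cite{J}, the indices of subfactors of the
hyperfinite II$_1$ factor $R$ fill the set
$\{4\cos^2(\pi/n)\mid n\geq 3\}\cup[4,\infty]$. The subfactors which realize the
continuous part in \cite{J} have a non-trivial relative commutant. Jones asked
which values remain for {\it irreducible} subfactors, i.e., what is the set
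$$
{\cal C}(R)=\{\,[R:N]\ \mid\ N\subset R,\ N'\cap R=\C,\ [R:N]<\infty\,\}.
$$
Hyperfiniteness is the whole difficulty: S.~Popa \cite{P1} realized every
$\lambda>4$ by an irreducible inclusion of non-hyperfinite factors.

Elements of ${\cal C}(R)$ above $4$ were obtained from Hecke algebras \cite{W}
and from commuting squares attached to particular graphs \cite{GHJ}, \cite{Sch},
\cite{BC}. Infinite graphs were used by U.~Haagerup and J.~Schou \cite{Sch}, and
D.~Bisch \cite{Bi} found the value $9/2$, which is not an algebraic integer. As
far as we know, all the values found so far are algebraic, and it was not known
whether ${\cal C}(R)$ is uncountable. A discussion of the problem and of its
relation to norms of graphs can be found in \cite{P2}. Our result is the
following.
\medskip

\noindent{\bf Theorem.} {\it For every real $\lambda\geq 41^2=1681$ there is a
subfactor $N\subset R$ of index $\lambda$ whose higher relative commutants are
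generated by the Jones projections. In particular,
$[1681,\infty)\subset{\cal C}(R)$.}
\medskip

The constant has not been optimized, and we obtain nothing new about
${\cal C}(R)\cap(4,1681)$.
\medskip

{\bf 0.2.} D.~Nikshych and L.~Vainerman compared several versions of a
finite-dimensional {\it quantum groupoid} in \cite{NV1}, and described
subfactors of depth 2 and of finite depth by such objects in \cite{NV2},
\cite{NV3}. The index is then an algebraic integer. To let it vary continuously,
we use a quantum groupoid whose two Cartan subalgebras are the algebras of
functions on the vertices of an infinite weighted graph $\Gamma$. Quantum
groupoids of this kind were studied by T.~Hayashi \cite{Hay} and by
K.~De~Commer and T.~Timmermann \cite{DT}. Their representations are the
biunitary {\it connections} of A.~Ocneanu \cite{O}, with operator entries.

Ocneanu's string algebra construction turns a connection into a subfactor. The
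subfactor is hyperfinite as soon as the entries lie in a hyperfinite algebra
with a suitable trace; they need not be matrices. For compact Kac algebras this
possibility was used by S.~Vaes \cite{V}. The real task is to find a connection
which joins different vertices of $\Gamma$, since otherwise one does not even
get factors.
\medskip

{\bf 0.3.} We construct such a connection when $\Gamma$ is a half-line with
double edges and at least $36$ loops at each vertex. The norm of a graph of this
form can be any number $\delta\geq 41$. The entries of the connection are
kernels on a union of circles, supported by translations and reflections, so
they generate an injective algebra. The entries involving an edge of the
half-line are given by a formula. The loops leave enough room to complete them
to a biunitary. Two classical devices enter here: the matching of adjacent
intervals by reflections, as in the local cosine bases of R.~Coifman and
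Y.~Meyer \cite{CM}, and the unitary dilation of P.~Halmos \cite{Hal}.

Section 1 fixes the notation for string algebras and connections and lists the
results we quote. Section 2 associates a subfactor with a family of connections
and computes its relative commutants; it adapts known techniques. Section 3
contains the main construction and does not depend on Section 2. The theorem is
deduced in Section 4.

Throughout, $R_\infty$ is the hyperfinite II$_\infty$ factor with its trace
$\Tr$, and $[\,\cdot\,]$ equals $1$ or $0$ according as the enclosed statement
is true or false.


\section{Preliminaries}

\subsection{Quoted results}

{\bf (A)} {\it Basic construction} (\cite{PP}, \cite{SS}). Let $N\subset M$ be
von Neumann algebras with a faithful normal tracial state, and $E:M\to N$ the
trace preserving expectation. Let $M_1$ be generated by $M$ and a projection $e$
of central support $1$, such that $eXe=E(X)e$ for $X\in M$ and $X\mapsto Xe$ is
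injective on $N$. Then $(M_1,e)$ is the basic construction for $N\subset M$. In
particular, $M_1$ is a factor if $N$ is. If $N,M,M_1$ are II$_1$ factors, then
$[M:N]=\tau(e)^{-1}$.
\medskip

{\bf (B)} {\it Injectivity} \cite{Co}. An injective finite von Neumann algebra
with separable predual is approximately finite-dimensional. Hence, given a
faithful normal finite trace on it, it has a trace preserving (non-unital)
embedding into $R_\infty$. If it is a II$_1$ factor, it is isomorphic to $R$.
\medskip

{\bf (C)} {\it Free orthogonal quantum groups.} Let ${\cal O}_d$ be the
universal unital $*$-algebra generated by the entries of a unitary $d\times d$
matrix $o$ with $o_{ij}^*=o_{ij}$. Let $o^{\otimes k}$ be the matrix
$(o_{i_1j_1}\cdots o_{i_kj_k})$. For a non-crossing pairing $\pi$ of $k+l$
points, let $T_\pi:(\C^d)^{\otimes l}\to(\C^d)^{\otimes k}$ be the matrix whose
entry is $1$ if all paired indices agree, and $0$ otherwise. For $d\geq2$ the
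$T_\pi$ form a basis of the space of scalar matrices $T$ with
$o^{\otimes k}T=To^{\otimes l}$ \cite{Ba}. For $d\geq4$ the finite-dimensional
$*$-representations separate the elements of ${\cal O}_d$ \cite{Ch}. Countably
many of them suffice, because ${\cal O}_d$ has countable dimension.

\subsection{Weighted graphs and string algebras}

\begin{definition}
A {\it weighted graph} $\Gamma$ of {\it modulus} $\delta>0$ consists of a
countable set $V$ of vertices, a set $\E$ of edges with finite-to-one source and
target maps $s,t:\E\to V$, an involution $a\mapsto\bar a$ of $\E$ with
$s(\bar a)=t(a)$, and numbers $\mu_v>0$ such that
$$
\sum_v\mu_v^2=1,\qquad \sum_{s(a)=v}r_a=\delta\quad(\forall v\in V),
\qquad\mbox{where}\quad r_a=\mu_{t(a)}/\mu_{s(a)}.
$$
The involution may have fixed points.
\end{definition}

Let $\E^n$ be the set of paths of length $n$, with $\E^0=V$. A {\it base} is a
factor $B\cong R_\infty$ with a fixed trace $\Tr$ and mutually orthogonal
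projections $q_v\ (v\in V)$ such that $\Tr q_v=\mu_v$. The {\it string algebra}
$A_n(B)$ consists of the bounded matrices $X=(X_{\al\al'})_{\al,\al'\in\E^n}$
with
$$
X_{\al\al'}\in q_{s(\al)}Bq_{s(\al')},\qquad
X_{\al\al'}=0\quad\mbox{if}\quad t(\al)\neq t(\al').
$$
It is a direct sum of hyperfinite II$_1$ factors, one for each terminal vertex.
It has the faithful normal tracial state
$$
\tau(X)=\delta^{-n}\sum\nolimits_\al\mu_{t(\al)}\Tr X_{\al\al}.
$$
The formula $X_{\al a,\al'a'}=[a=a']X_{\al\al'}$ defines a trace preserving
inclusion $A_n(B)\subset A_{n+1}(B)$. The corresponding expectation is
$$
E_n(X)_{\al\al'}=\delta^{-1}\sum_{s(a)=t(\al)}r_aX_{\al a,\al'a}
\qquad(t(\al)=t(\al')).
$$
For $n\geq1$ let $e_n\in A_{n+1}(B)$ have the entries
$$
(e_n)_{\al a\bar a,\,\al b\bar b}=\delta^{-1}(r_ar_b)^{1/2}q_{s(\al)}
\qquad(\al\in\E^{n-1},\ s(a)=s(b)=t(\al)),
$$
all others being $0$. Finally, let $P_n$ be the algebra of bounded scalar
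matrices $(Y_{\al\al'})$ over $\E^n$ such that $Y_{\al\al'}=0$ unless $\al,\al'$
have the same source and the same target. It embeds into $A_n(B)$ by
$j_B(Y)_{\al\al'}=Y_{\al\al'}q_{s(\al)}$.

\begin{proposition}\label{string}
a) $e_n$ is a projection, $E_n(e_n)=\delta^{-2}$, and $e_nXe_n=E_{n-1}(X)e_n$
for all $X\in A_n(B)$.

b) $e_n$ has central support $1$ in $A_{n+1}(B)$ and generates this algebra
together with $A_n(B)$.

c) $A_0(B)'\cap A_n(B)=j_B(P_n)$.
\end{proposition}
{\it Proof.} a) Multiply the matrices, using $\sum_{s(a)=v}r_a=\delta$ and
$r_ar_{\bar a}=1$.

b) The component of $e_n$ in each of the factor summands is non-zero. Let
$X\in A_{n+1}(B)$. The non-zero entries of $Xe_n$ have the form
$(Xe_n)_{\be b,\,\al a\bar a}=r_a^{1/2}Z_{\be b,\al}$. Then
$E_n(Xe_n)_{\be,\al a}=\delta^{-1}r_a^{-1/2}Z_{\be\bar a,\al}$, which gives
$Xe_n=\delta^2E_n(Xe_n)e_n$. So the weakly dense ideal generated by $e_n$ is
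spanned by $A_n(B)e_nA_n(B)$.

c) We have $A_0(B)=\oplus_v\,q_vBq_v$, and each $q_vBq_v$ is a factor.\eop

The trace $\tau\circ j_B$ on $P_n$ does not depend on $B$. Neither do the
elements $j_B^{-1}(e_i)$, which we again denote by $e_i$. Let $\TL_n\subset P_n$
be the finite-dimensional algebra generated by $1,e_1,\dots,e_{n-1}$; thus
$\TL_0=\TL_1=\C$.

\subsection{Connections}

\begin{definition}\label{connection}
Let $Q$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$.
A {\it connection} on $\Gamma$ over $Q$ consists of mutually orthogonal
projections $p_{vw}\in Q\ (v,w\in V)$ and elements
$u_{ab}\in p_{s(a)s(b)}Q\,p_{t(a)t(b)}$ $(a,b\in\E)$ subject to three axioms.

1) For all $v,w$ the matrix $U^{vw}=(u_{ab})$, with rows $b\in t^{-1}(w)$ and
columns $a\in s^{-1}(v)$, is unitary in the sense that
$$
\sum_{t(b)=w}u_{ab}^*u_{a'b}=[a=a']\,p_{t(a)w},\qquad
\sum_{s(a)=v}u_{ab}u_{ab'}^*=[b=b']\,p_{v\,s(b)}.
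$$

2) $u_{\bar a\bar b}=(r_b/r_a)^{1/2}u_{ab}^*$.

3) $\sum_v\mu_v\Tr p_{vw}=\mu_w$ and $\sum_w\mu_w\Tr p_{vw}=\mu_v$.

\noindent The connection is {\it hyperfinite} if $Q$ has a normal trace
preserving embedding into $R_\infty$.
\end{definition}

\begin{remark}
Axioms 1) and 2) are the relations of the quantum groupoid mentioned in
{\bf 0.2}. Its coproduct $u_{ab}\mapsto\sum_cu_{ac}\otimes u_{cb}$ is not unital,
and its Cartan subalgebras are generated by the projections $\sum_wp_{vw}$ and
$\sum_vp_{vw}$ respectively. No general theory of such objects will be needed.
\end{remark}

For paths $\al=a_1\cdots a_n$ and $\be=b_1\cdots b_n$ put
$u_{\al\be}=u_{a_1b_1}\cdots u_{a_nb_n}$; for $n=0$ put $u_{vw}=p_{vw}$. Axiom
1), the orthogonality of the $p_{vw}$ and induction on $n$ give
\begin{equation}\label{paths}
\sum_{t(\be)=w}u_{\al\be}^*u_{\al'\be}=[\al=\al']\,p_{t(\al)w},\qquad
\sum_{s(\al)=v}u_{\al\be}u_{\al\be'}^*=[\be=\be']\,p_{v\,s(\be)}.
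\end{equation}
By 2), $u_{\bar ab'}=(r_{\bar b'}/r_a)^{1/2}u_{a\bar b'}^*$, so 1) also gives
\begin{equation}\label{cup}
\sum_{s(a)=v}r_a^{1/2}u_{ab}u_{\bar ab'}=[b'=\bar b]\,r_b^{1/2}p_{v\,s(b)}.
\end{equation}

\begin{definition}
An element $Y\in P_n$ is {\it flat} for a connection $u$ if
\begin{equation}\label{flat}
\sum\nolimits_{\al'}Y_{\al'\al}\,u_{\al'\be}
=\sum\nolimits_{\be'}Y_{\be\be'}\,u_{\al\be'}\qquad(\forall\al,\be\in\E^n).
\end{equation}
\end{definition}

\begin{example}\label{examples}
a) Let $Q=B(\ell^2(V))$, with matrix units $f_{vw}$ and the usual trace. Then
$p_{vw}=[v=w]f_{vv}$, $u_{ab}=[a=b]f_{s(a)t(a)}$ is the {\it trivial}
connection.

b) Suppose that there are $d$ loops at a vertex $v$, all fixed by the
involution. Take a unital $*$-representation of ${\cal O}_d$ in $M_m(\C)$. Tensor
the trivial connection with $1\in M_m(\C)$, using the normalized trace. Then, for
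loops $a,b$ at $v$, replace $u_{ab}$ by $f_{vv}\otimes o_{ba}$. We call the
result a {\it local} connection at $v$. It is hyperfinite.

c) Given connections over $(Q_i,\Tr_i)$ and positive numbers $\theta_i$ with sum
$1$, their direct sum is a connection over
$(\oplus_iQ_i,\sum_i\theta_i\Tr_i)$. It is hyperfinite if the summands are. An
element is flat for it iff it is flat for each summand.
\end{example}


\section{Connections and subfactors}

\subsection{The embedding defined by a connection}

Let $B$ be a base and $u$ a hyperfinite connection, viewed over $Q=R_\infty$. By
axiom 3), $B'=B\otimes Q$ with the projections $q'_w=\sum_vq_v\otimes p_{vw}$ is
again a base.

\begin{proposition}\label{embedding}
The formula
$$
\iota(X)_{\be\be'}=\sum\nolimits_{\al,\al'}X_{\al\al'}\otimes
u_{\al\be}u_{\al'\be'}^*
$$
defines normal unital trace preserving $*$-homomorphisms
$\iota:A_n(B)\to A_n(B')$. They commute with the inclusions $A_n\subset A_{n+1}$
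and with the expectations $E_n$, and $\iota(e_n)=e_n$.
\end{proposition}
{\it Proof.} Let $W$ be the matrix with the entry $1\otimes u_{\al\be}$ in row
$\be$ and column $\al$. By (\ref{paths}), its finite submatrices
$\{s(\al)=v,\ t(\be)=w\}$ are partial isometries with mutually orthogonal initial
projections and mutually orthogonal final projections. So $W$ is a partial
isometry, and $W^*W$ is diagonal with entries $1\otimes\sum_wp_{t(\al)w}$. This
projection commutes with $X\otimes1$. Hence $\iota(X)=W(X\otimes1)W^*$ is a
normal $*$-homomorphism.

The entry $\iota(X)_{\be\be'}$ lies in $q'_{s(\be)}B'q'_{s(\be')}$ and vanishes
if $t(\be)\neq t(\be')$. The second relation (\ref{paths}) gives $\iota(1)=1$.
The first one and axiom 3) give
$$
\tau(\iota(X))=\delta^{-n}\sum\nolimits_\al\Tr X_{\al\al}
\sum\nolimits_w\mu_w\Tr p_{t(\al)w}=\tau(X).
$$
Compatibility with the inclusions is the second relation of axiom 1). By
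(\ref{cup}), the entry of $\iota(e_n)$ at $(\be bc,\be'b'c')$ equals
$$
\delta^{-1}[c=\bar b]\,[c'=\bar b']\,(r_br_{b'})^{1/2}
\sum\nolimits_\al q_{s(\al)}\otimes u_{\al\be}u_{\al\be'}^*,
$$
and the last sum is $[\be=\be']q'_{s(\be)}$. Thus $\iota(e_n)=e_n$. Now
Proposition \ref{string} a) gives $\iota(E_{n-1}X)e_n=E_{n-1}(\iota X)e_n$ for
$X\in A_n(B)$. Applying $E_n$, we get $\iota E_{n-1}=E_{n-1}\iota$.\eop

\subsection{Higher relative commutants}

Define $S_u:P_n\to P_n$ by requiring that $j_{B'}(S_uY)$ be the trace preserving
expectation of $\iota(j_BY)$ onto $j_{B'}(P_n)$. This map is contractive for the
operator norm and for the norm of $L^2(P_n,\tau)$.

\begin{lemma}\label{markov}
a) $S_u$ does not depend on $B$. It is the identity for the trivial connection,
and equals $\sum_i\theta_iS_{u_i}$ for a direct sum as in Example
\ref{examples}~c).

b) If $S_uY=Y$, then $Y$ is flat.
\end{lemma}
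{\it Proof.} a) All three statements are read from the formula
$$
\tau(Z^*S_uY)=\delta^{-n}\sum\mu_{s(\al)}\mu_{t(\be)}\,
Y_{\al\al'}\overline{Z_{\be\be'}}\,\Tr(u_{\al\be}u_{\al'\be'}^*),
$$
valid for finitely supported $Y,Z\in P_n$.

b) The expectation does not decrease the $L^2$-norm of $\iota(j_BY)$, so it fixes
this element: $\iota(j_BY)=j_{B'}Y$. Multiplying by $W$ on the right, we get
$W(j_BY\otimes1)=(j_{B'}Y)W$. The entry $(\be,\al)$ of this equality is
(\ref{flat}) tensored with $q_{s(\al)}$.\eop

\begin{theorem}\label{criterion}
Let $\Gamma$ be a weighted graph of modulus $\delta$ with a countable family of
hyperfinite connections. Suppose that, for each $n\geq0$, every element of $P_n$
which is flat for the whole family lies in $\TL_n$. Then there is an inclusion
$M_0\subset M_1$ of hyperfinite {\rm II}$_1$ factors of index $\delta^2$ whose
Jones tower satisfies $M_0'\cap M_n=\TL_n$ for all $n$.
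\end{theorem}
{\it Proof.} a) Let $u$ be a direct sum of all members of the family and of the
trivial connection, the latter with weight $1/2$. By Lemma \ref{markov} a),
$S=S_u$ has the form $(1+S')/2$, where $S'$ is a contraction of $L^2(P_n)$. Hence
$$
\|S^m(1-S)\|\leq2^{-m-1}\sum\nolimits_i
\left|\binom mi-\binom m{i-1}\right|\longrightarrow0 .
$$
Since $S$ is a contraction, the range of $1-S$ is dense in $\ker(1-S)^\perp$. So
$S^m$ converges strongly to the orthogonal projection $\Pi$ onto $\ker(1-S)$.

If $Y\in P_n$, then $\|S^mY\|\leq\|Y\|$, so $\Pi Y\in P_n$. By Lemma
\ref{markov} b) and the hypothesis, $\Pi Y\in\TL_n$. As
$\|\Pi Y\|_2^2=\langle Y,\Pi Y\rangle$, it follows that
\begin{equation}\label{decay}
\|S^mY\|_2\to0\qquad\mbox{for all $Y\in P_n$ orthogonal to $\TL_n$.}
\end{equation}

b) Choose a base $B_0$ and put $B_{k+1}=(B_k)'$, always with the connection $u$.
Identify $A_n(B_k)$ with its image under $\iota$. Let $M_n$ be the weak closure
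of $\bigcup_kA_n(B_k)$ in the GNS representation of the trace $\tau$ on
$\bigcup_{n,k}A_n(B_k)$. The algebras $M_0\subset M_1\subset\cdots$ are finite,
injective and infinite-dimensional, and have separable preduals.

Let $X\in M_0'\cap M_n$. Its expectation onto $A_n(B_k)$ commutes with
$A_0(B_k)$. By Proposition \ref{string} c) it equals $j_{B_k}(X_k)$ for some
$X_k\in P_n$, and $\|X_k\|_2\leq\|X\|_2$. For $Y\in P_n$ we have
$$
\langle X_k,Y\rangle=\langle X,j_{B_k}Y\rangle
=\langle j_{B_{k+1}}X_{k+1},\,j_{B_k}Y\rangle=\langle X_{k+1},SY\rangle .
$$
Therefore $\langle X_k,Y\rangle=\langle X_{k+m},S^mY\rangle$ for all $m$, and
(\ref{decay}) shows that $X_k\in\TL_n$. The copy $j_{B_k}(\TL_n)$ does not depend
on $k$, because $\iota(e_i)=e_i$. Since $j_{B_k}(X_k)\to X$ in $L^2$, we get
$X\in\TL_n$. Conversely, $\TL_n$ commutes with every $A_0(B_k)$. So
$M_0'\cap M_n=\TL_n$.

c) The cases $n=0,1$ show that $M_0$ and $M_1$ are factors; they are isomorphic
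to $R$ by (B). By Proposition \ref{embedding}, the expectation $M_{n+1}\to M_n$
restricts to $E_n$ on each $A_{n+1}(B_k)$. Hence statements a) and b) of
Proposition \ref{string} hold for the algebras $M_n$. The relation
$E_n(e_n)=\delta^{-2}$ shows that $X\mapsto Xe_n$ is injective on $M_{n-1}$. By
(A), $(M_n)$ is the Jones tower of $M_0\subset M_1$, and the index is
$\tau(e_1)^{-1}=\delta^2$.\eop


\section{A connection joining all vertices}

From now on $\delta\geq41$ is a fixed real number.

\subsection{The graph}

Define $\rho_0,\rho_1,\ldots\in[\frac12,1)$ successively by the condition that
$$
d_0=\delta-2\rho_0,\qquad d_v=\delta-2/\rho_{v-1}-2\rho_v\quad(v\geq1)
$$
be integers. There is exactly one choice at each step. We have $d_v>\delta-6$,
so $d_v\geq36$.

\begin{lemma}
$\sup_v\rho_{v-1}\rho_v<1$.
\end{lemma}
{\it Proof.} If $\delta\in\Z$, then all $\rho_v$ equal $1/2$. Let
$\delta\notin\Z$, and suppose that $\rho_{v-1}\rho_v\to1$ along a subsequence.
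Then the numbers $2/\rho_{v-1}+2\rho_v\in\delta+\Z$ tend to $4$ along it, which
is impossible.\eop

So the numbers $\mu_v$ defined by $\mu_{v+1}=\rho_v\mu_v$ decrease
exponentially, and we can choose $\mu_0>0$ with $\sum\mu_v^2=1$.

Let $\Gamma_\delta$ have the vertices $0,1,2,\ldots$ and the following edges.
From $v$ to $v+1$ there are two {\it outward bridges}; their reverses are the
{\it inward bridges}. At $v$ there are $d_v$ {\it loops}, fixed by the involution
and numbered $1,\dots,d_v$. The loops $1,\dots,24$ are called {\it main}, and the
loops $25,\dots,36$ {\it auxiliary}. By the choice of $d_v$, this is a weighted
graph of modulus $\delta$. The rest of the section proves the following
statement.

\begin{theorem}\label{main connection}
There is a hyperfinite connection on $\Gamma_\delta$ such that

a) $p_{vw}\neq0$ for all $v,w$;

b) if $b$ is a bridge and $u_{ab}\neq0$, then $a$ is a main loop.
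\end{theorem}

\subsection{The algebra of coefficients}

Let $\Lambda\subset\R$ be the countable group generated by the numbers
$\mu_v\mu_w$. Put
$$
\Omega_{vw}=\big((\R\setminus\Lambda)/2\mu_v\mu_w\Z\big)\times\Z_2 .
$$
We give this set one quarter of the product of the Lebesgue and counting
measures, so its mass is $\mu_v\mu_w$. Let $\Omega$ be the disjoint union of all
$\Omega_{vw}$; its mass is finite. Call two points $(y,\eps)$ and $(y',\eps')$ of
$\Omega$, possibly in different components, equivalent if $y'\in\pm y+\Lambda$.
This is a countable measure preserving Borel equivalence relation $\Rel$.

Let $Q$ be the von Neumann algebra of $\Rel$, with its canonical trace
\cite{FM}. The solvable group $G=\Lambda\rtimes\Z_2$ acts essentially freely on
$\R$ by translations and reflections. Identifying each circle with an interval,
we see that $Q$ is a corner of $(L^\infty(\R)\rtimes G)\otimes B(\ell^2)$. So $Q$
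is injective, and by (B) every connection over $Q$ is hyperfinite.

Let $p_{vw}$ be the characteristic function of $\Omega_{vw}$. Then
$\Tr p_{vw}=\mu_v\mu_w$, which gives axiom 3) and statement a) of the theorem.

A bounded Borel kernel on $\Rel$, with a bounded number of non-zero entries in
each row and column, defines an element of $Q$. Products and adjoints of such
elements are computed as for matrices. We shall define each $u_{ab}$ by a real
kernel $u_{ab}(\xi,\eta)$ of this kind. Then $U^{vw}$ becomes a real matrix with
\begin{eqnarray*}
\mbox{rows}&(b,\xi),&t(b)=w,\quad\xi\in\Omega_{v\,s(b)},\\
\mbox{columns}&(a,\eta),&s(a)=v,\quad\eta\in\Omega_{t(a)\,w}.
\end{eqnarray*}
We speak of {\it loop rows} and {\it bridge rows} according to the nature of $b$,
and similarly for columns. A loop row $(b,\xi)$ or a loop column $(a,\xi)$ is
said to {\it lie at} the point $\xi\in\Omega_{vw}$. To obtain axiom 1), we shall
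make $U^{vw}$ a direct sum of orthogonal matrices of size at most $3$.

\subsection{Entries involving a bridge}

If $a$ and $b$ are both bridges, we put $u_{ab}=0$.

Fix $v,w$ and write $L=\mu_v\mu_w$. List the bridges leaving $v$ as
$a^1,\dots,a^m$. For $v=0$ we have $m=2$. For $v\geq1$ we have $m=4$, and we use
the order inward, outward, outward, inward. Define the {\it cuts} by $c_0=0$ and
$c_i=c_{i-1}+r_{a^i}L$. They belong to $\Lambda$, and
\begin{equation}\label{lastcut}
c_m=(\delta-d_v)L\equiv\delta L\pmod{L\Z}.
\end{equation}

Let $a=a^i$ and $L'=r_aL$. A {\it flag} of $a$ is a triple $\phi=(x,\eps,\eps')$
with $x\in(0,L+L')\setminus\Lambda$ and $\eps,\eps'\in\Z_2$. Its {\it weight} is
$$
g(\phi)=\min(x,\ L,\ L',\ L+L'-x),
$$
and its {\it position} $\pi_a(\phi)\in\Omega_{vw}$ is given by
$$
\pi_a(x,0,\eps')=(c_{i-1}+x+\eps'L,\ 0),\qquad
\pi_a(x,1,\eps')=(c_i-x+\eps'L,\ 1).
$$
The same definitions apply to $\bar a$ and the pair $(t(a),w)$, with $L$ and $L'$
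interchanged. We identify the flag $(x,\eps,\eps')$ of $a$ with the flag
$(x,\eps',\eps)$ of $\bar a$; this respects the weights. The maps $\pi_a$ and
$\pi_{\bar a}$ are surjective. Their fibres consist, respectively, of all flags
of the form
\begin{equation}\label{fibres}
(x+jL,\ \eps,\ \eps'+j)\qquad\mbox{and}\qquad(x+jL',\ \eps+j,\ \eps'),
\qquad j\in\Z.
\end{equation}

We attach three data to a flag $(x,\eps,\eps')$ of $a$.
\begin{itemize}
\item Its {\it colour} records which of the two parallel pairs $\{a,\bar a\}$ it
belongs to, and the parity of $\min(s(a),t(a))$. There are four colours, and the
bridges leaving $v$ have different colours.
\item Its {\it type} is {\it rising} if $x<\min(L,L')$, {\it falling} if
$x>\max(L,L')$, and {\it level} otherwise.
\item Its {\it bit} is $\eps'$ if $a$ is outward, and $\eps$ if $a$ is inward.
\end{itemize}
These data are the same whether the flag is viewed from $a$ or from $\bar a$. Fix
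a numbering of the $4\cdot3\cdot2=24$ possible triples. Then every flag
determines a main loop at $w$, which we call its {\it label}.

\begin{lemma}\label{flags}
a) The flags in a fibre of $\pi_a$, or of $\pi_{\bar a}$, have different types.

b) The total weight of a fibre of $\pi_a$ is $L'$, and that of a fibre of
$\pi_{\bar a}$ is $L$.
\end{lemma}
{\it Proof.} a) Since $1/2\leq L'/L\leq2$, each type corresponds to an open
interval of length at most $\min(L,L')$. Now use (\ref{fibres}).

b) The weight is the length of $(x-L',x)\cap(0,L)$, and the translates of
$(x-L',x]$ by $L'\Z$ tile $\R$. This gives the second statement. The first one is
symmetric to it.\eop

For a loop $b$ at $w$ we put
\begin{equation}\label{bridge}
u_{ab}\big(\pi_a(\phi),\pi_{\bar a}(\phi)\big)=\big(g(\phi)/L\big)^{1/2}
\qquad\mbox{for each flag $\phi$ of $a$ with label $b$,}
\end{equation}
and let all other entries of $u_{ab}$ be $0$. The corresponding entry of
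$u_{\bar ab}$ is $(g(\phi)/L')^{1/2}$. So $u_{\bar ab}=r_a^{-1/2}u_{ab}^*$, as
axiom 2) requires.

If $a$ is a loop and $b$ a bridge, we use the evident bijections
$\Omega_{vw}\cong\Omega_{wv}$ and put
\begin{equation}\label{transpose}
u_{ab}(\xi,\eta)=u_{\bar ba}(\eta,\xi).
\end{equation}
Then $u_{a\bar b}=r_b^{1/2}u_{ab}^*$, which is again axiom 2), and statement b) of
Theorem \ref{main connection} holds. Formula (\ref{transpose}) says that the
bridge rows of $U^{vw}$ are the transposed bridge columns of $U^{wv}$.

\subsection{Chains and links}

We keep $v,w,a=a^i,L,L'$ as above. A {\it chain} of $a$ is a fibre of
$\pi_{\bar a}$. We write its flags as
$$
\phi_j=(x+jL',\ \eps+j,\ \eps'),\qquad j=0,\dots,k-1,\qquad 0<x<L'.
$$
The chains correspond to the bridge columns of $U^{vw}$, and these columns are
unit vectors by Lemma \ref{flags} b). There are four possibilities:
\begin{center}
\begin{tabular}{llll}
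$a$ outward,&$x<L-L'$:&$k=3$,&types rising, level, falling;\\
$a$ outward,&$x>L-L'$:&$k=2$,&types rising, falling;\\
$a$ inward,&$x<L$:&$k=2$,&types rising, falling;\\
$a$ inward,&$x>L$:&$k=1$,&type level.
\end{tabular}
\end{center}
The {\it class} of a chain with $k\geq2$ is the bit of $\phi_0$.

\begin{lemma}\label{disjoint}
a) The flags in all the chains of a given bridge and a given class have pairwise
different positions. The same holds for the chains of a given bridge with $k=1$.

b) Consider two chains of bridges leaving $v$ which have a label in common. Then
they belong to the same bridge, and either have the same class or both have
$k=1$.
\end{lemma}
{\it Proof.} Chains of different bridges have different colours, so we may fix
$a$.

Let $a$ be outward. All flags of a chain have the bit $\eps'$, which is its
class; this gives b). Since $L+L'<2L$, a fibre of $\pi_a$ has at most two flags.
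Their bits differ by (\ref{fibres}), which gives a).

Let $a$ be inward. A chain of class $\eps$ consists of a rising flag with bit
$\eps$ and a falling flag with bit $\eps+1$, while level flags occur only for
$k=1$. This gives b). The bit of a flag is the second coordinate of its position,
and two flags of the same type have different positions by Lemma \ref{flags} a).
This gives a).\eop

A {\it link} of $a$ is a pair of consecutive flags of a chain:
$$
(x,\eps,\eps'),\quad(x+L',\eps+1,\eps'),\qquad0<x<L.
$$
It is said to be {\it attached} to the cut $c=c_{i-1}$ if $\eps=0$, and to the
cut $c=c_i$ if $\eps=1$. As $c_i=c_{i-1}+L'$, the positions of its two flags are
\begin{equation}\label{couple}
\xi^+=(c+x+\eps'L,\ 0),\qquad\xi^-=(c-x+\eps'L,\ 1).
\end{equation}
They come in the order $\xi^+,\xi^-$ if $\eps=0$, and in the order $\xi^-,\xi^+$
if $\eps=1$.

Give the extreme cuts $c_0,c_m$ the {\it threshold} $\kappa=\rho_0$, and all other
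cuts the threshold $\kappa=\rho_v$. The {\it head} of a link attached to a cut of
threshold $\kappa$ is its second flag if $x<\kappa L$, and its first flag
otherwise.

If $a$ is outward, both adjacent cuts have $\kappa L=\rho_vL=L'$; this includes
the case $v=0$. So the head of every link in a chain of $a$ is $\phi_1$. If $a$ is
inward, a chain contains at most one link. Thus in each chain with $k\geq2$ all
the links have the same head, which we call the head of the chain. By the list
above, the other flag of a link is rising if it comes first and falling if it
comes second. Its weight is therefore
\begin{equation}\label{tail}
x\quad\mbox{if}\quad x<\kappa L,\qquad L-x\quad\mbox{if}\quad x\geq\kappa L.
\end{equation}

\subsection{Entries between loops}

It remains to define $u_{ab}$ for a loop $a$ at $v$ and a loop $b$ at $w$. These
elements occur only in $U^{vw}$, and for them axiom 2) reads
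\begin{equation}\label{symmetric}
u_{ab}(\xi,\eta)=u_{ab}(\eta,\xi).
\end{equation}
Call an entry of $U^{vw}$ {\it diagonal} if its row and column are a loop row and
a loop column lying at the same point. Condition (\ref{symmetric}) puts no
restriction on diagonal entries.

\begin{proposition}\label{completion}
For all $v,w$ there are real Borel kernels $u_{ab}$ on $\Rel$, for $a$ a loop at
$v$ and $b$ a loop at $w$, which satisfy {\rm(\ref{symmetric})} and make $U^{vw}$
a direct sum of orthogonal matrices of size at most $3$.
\end{proposition}
{\it Proof.} We start with zero kernels and fill in entries in five steps.

a) {\it Bridge columns.} For each bridge leaving $v$ and each of its two classes
we reserve auxiliary loops at $v$: two if the bridge is outward, one if it is
inward. This takes at most $2\cdot2\cdot2+2\cdot2\cdot1=12$ loops, so we can take
them all different.

Let $\phi_0,\dots,\phi_{k-1}$ be a chain, with labels $b_i$ and positions $\xi_i$.
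The non-zero entries of its bridge column are $\gamma_i=(g(\phi_i)/L)^{1/2}$, in
the rows $(b_i,\xi_i)$. For $k=1$ this is already an orthogonal block.

For $k\geq2$ let $\phi_h$ be the head. Let $C$ be the reflection of $\R^k$
exchanging the $h$-th basis vector with the unit vector $(\gamma_i)$. The matrix
$C$ is symmetric and orthogonal, and $C_{ih}=\gamma_i$. Denote by $z_j$
$(j\neq h)$ the loops reserved for the bridge and class of the chain, in
increasing order. For $j\neq h$ we put
\begin{eqnarray}
C_{ij}&\mbox{in row $(b_i,\xi_i)$ and column $(z_j,\xi_j)$,}
&\mbox{for all }i;\label{block}\\
C_{ij}&\mbox{in row $(b_i,\xi_j)$ and column $(z_j,\xi_i)$,}
&\mbox{for }i\neq j.\label{copy}
\end{eqnarray}
The entries (\ref{block}), together with the bridge column, form the orthogonal
block $C$. The entries (\ref{copy}), which we call {\it copies}, ensure
(\ref{symmetric}).

Within one chain the $b_i$ are different, and so are the $\xi_i$ and the $z_j$.
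The loop rows and loop columns used by the chain belong to $\{b_i\}\times\{\xi_j\}$
and $\{z_j\}\times\{\xi_i\}$. By Lemma \ref{disjoint}, these sets are disjoint for
different chains. So the blocks do not overlap, and each copy is alone in its row
and in its column.

b) {\it Bridge rows.} Carry out step a) for the pair $(w,v)$, transpose the result
and insert it into $U^{vw}$. By (\ref{transpose}), this includes every bridge row
in an orthogonal block. It creates further copies and preserves
(\ref{symmetric}). Step a) used main loop rows and auxiliary loop columns, whereas
this step uses auxiliary loop rows and main loop columns. So the two steps do not
interfere.

c) {\it Pairing the copies.} Say that a copy {\it goes from $\xi$ to $\eta$} if
its row lies at $\xi$ and its column at $\eta$. We claim that the copies can be
divided into pairs, so that the two members of a pair have the same value and go
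between the same two points in opposite directions.

In a chain with $k=3$, we pair the copies of $C_{02}$ and $C_{20}$ with each
other. We do the same in step b).

The remaining copies of step a) are those with $i=h$. There is exactly one for
each link. It goes to the position of the head from the position of the other flag
$\phi_j$, and its value is $C_{hj}=\gamma_j$. By (\ref{couple}) and (\ref{tail}),
the copy of the link with parameters $x,\eps,\eps'$ is as follows:
\begin{center}
\begin{tabular}{c|c|c|c}
&value&$\eps=0$&$\eps=1$\\ \hline
$x<\kappa L$&$(x/L)^{1/2}$&from $\xi^+$ to $\xi^-$&from $\xi^-$ to $\xi^+$\\
$x\geq\kappa L$&$(1-x/L)^{1/2}$&from $\xi^-$ to $\xi^+$&from $\xi^+$ to $\xi^-$
\end{tabular}
\end{center}
Fix $x\in(0,L)\setminus\Lambda$ and $\eps'$. Two links with these parameters are
attached to an inner cut $c_i$, $0<i<m$: a link of $a^i$ with $\eps=1$ and a link
of $a^{i+1}$ with $\eps=0$. By the table their copies can be paired.

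Only one such link is attached to $c_0=0$, and it has $\eps=0$. The same is true
for the pair $(w,v)$, with the same $L$, the same points $\xi^\pm$ and the same
threshold $\rho_0$. The transposition in step b) reverses the direction of the
second copy, so these two copies can be paired.

This argument also applies to the last cut, where $\eps=1$. Indeed, by
(\ref{lastcut}) the last cuts for $(v,w)$ and $(w,v)$ differ by a multiple of $L$,
and in (\ref{couple}) such a difference is absorbed by a change of $\eps'$. The
claim is proved.

d) {\it Dilating the copies.} Take a pair of copies of value $\sigma$. Note that
$|\sigma|\leq1$, and that the row of each copy lies at the same point as the column
of the other. So by adding two diagonal entries we can turn the pair into the
orthogonal block
$$
\begin{pmatrix}\sigma&\sqrt{1-\sigma^2}\\-\sqrt{1-\sigma^2}&\sigma\end{pmatrix}.
$$
Now $U^{vw}$ is a direct sum of orthogonal blocks, apart from some zero loop rows
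and zero loop columns. Condition (\ref{symmetric}) still holds.

e) {\it The remaining rows and columns.} Fix $\xi\in\Omega_{vw}$. Put
$D=\sum u_{ab}(\xi,\eta)^2$, the sum being over all $\eta$, all loops $a$ at $v$
and all loops $b$ at $w$. Every non-zero row is a unit vector. So the number of
non-zero loop rows at $\xi$ is the sum of the squares of all their entries. By
Lemma \ref{flags} b), a bridge $a$ leaving $v$ contributes $L'/L=r_a$ to this sum,
and all bridges together contribute $\delta-d_v$. Hence the number of zero loop
rows at $\xi$ is
$$
d_w-(\delta-d_v)-D .
$$
In the same way, using (\ref{transpose}) and (\ref{symmetric}), the number of zero
loop columns at $\xi$ is $d_v-(\delta-d_w)-D$. The two numbers are equal. We match
these rows and columns in the increasing order of their loops, and put a diagonal
entry $1$ for each match.

Now every row and column of $U^{vw}$ belongs to exactly one orthogonal block. All
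entries were given by explicit Borel rules. The positions of the flags of a chain
are $\Rel$-equivalent, so the kernels are supported on $\Rel$.\eop

Proposition \ref{completion} gives axiom 1) and the remaining case of axiom 2).
Theorem \ref{main connection} is proved.


\section{Subfactors of the hyperfinite factor}

\subsection{Flat elements}

Let ${\cal F}$ be the following countable family of hyperfinite connections on
$\Gamma_\delta$. It contains the connection of Theorem \ref{main connection}. For
each vertex $v$, it also contains the local connections at $v$ given by a
countable separating family of finite-dimensional representations of
${\cal O}_{d_v}$, which exists by (C).

Let $\al,\be\in\E^n$ have the same source and the same target. Suppose that $k$
steps of $\be$ and $l$ steps of $\al$ are loops at $v$. Let these $k+l$ steps run
independently over all loops at $v$, the other steps being fixed. The
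corresponding entries $Y_{\be\al}$ of an element $Y\in P_n$ form a
$d_v^k\times d_v^l$ matrix. We call it a {\it $v$-block} of $Y$.

\begin{lemma}\label{local}
Let $Y$ be flat for ${\cal F}$. Then every $v$-block $T$ of $Y$ is a linear
combination of the matrices $T_\pi$. If those entries of $T$ vanish for which all
the varying loops have the number $25$ or $26$, then $T=0$.
\end{lemma}
{\it Proof.} For a local connection at $v$, relation (\ref{flat}) says that
$o^{\otimes k}T=To^{\otimes l}$ in the given representation. Hence this holds in
${\cal O}_{d_v}$, and $T=\sum\lambda_\pi T_\pi$ by (C). Restricting all indices to
two values turns the $T_\pi$ into the matrices $T_\pi$ for $d=2$. These are
linearly independent, which gives the second statement.\eop

\begin{proposition}\label{TL}
Every $Y\in P_n$ which is flat for ${\cal F}$ belongs to $\TL_n$.
\end{proposition}
{\it Proof.} a) Let $Y^0$ be the $0$-block of $Y$ formed by the paths which
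consist entirely of loops at the vertex $0$. By Lemma \ref{local},
$Y^0=\sum\lambda_\pi T_\pi$, the sum being over the non-crossing pairings of $n+n$
points.

Each such $\pi$ is a product of elementary Temperley--Lieb diagrams in which no
closed circle is formed. Let $Z_\pi\in\TL_n$ be the corresponding product of the
elements $\delta e_i$. An entry of $Z_\pi$ is a sum over assignments of an edge,
up to reversal, to each string of the diagram. Since every string reaches the
boundary, only loops at $0$ occur in the entries of $Z_\pi^0$. For these loops
$\bar a=a$ and $r_a=1$, so $Z_\pi^0=T_\pi$.

The elements of $\TL_n$ are flat by Proposition \ref{embedding} and Lemma
\ref{markov} b). Subtracting $\sum\lambda_\pi Z_\pi$, we may assume that $Y^0=0$.
We must then show that $Y=0$.

b) Let $u$ be the connection of Theorem \ref{main connection}. Multiply
(\ref{flat}) on the left by $u_{\al''\be}^*$ and sum over all $\be$ with
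$t(\be)=0$. By (\ref{paths}),
$$
Y_{\al''\al}\;p_{t(\al'')\,0}
=\sum_{t(\be)=t(\be')=0}Y_{\be\be'}\,u_{\al''\be}^*u_{\al\be'} .
$$
Suppose that $\al$ and $\al''$ contain no main loop. By Theorem
\ref{main connection} b), the only paths $\be,\be'$ that can contribute contain no
bridge. They end at $0$, so they consist of loops at $0$, and then
$Y_{\be\be'}=0$. Since $p_{t(\al'')\,0}\neq0$, we get $Y_{\al''\al}=0$.

c) We prove by induction on $v$ that $Y_{\be\al}=0$ whenever all main loops in
$\al$ and $\be$ are at vertices smaller than $v$. For $v=0$ this is b). Assume it
for $v$, and let all main loops in $\al,\be$ be at vertices not exceeding $v$. We
may suppose that $\al$ and $\be$ have the same source and target. Consider the
$v$-block containing $Y_{\be\al}$. The loops $25$ and $26$ are not main, so the
entries of this block that use only these loops at $v$ vanish by the induction
hypothesis. By Lemma \ref{local} the whole block vanishes. This completes the
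induction, and $Y=0$.\eop

\subsection{The main theorem}

\begin{theorem}
For every real $\lambda\geq1681$ there is a subfactor $N\subset R$ with
$[R:N]=\lambda$, such that its Jones tower
$N=M_0\subset R=M_1\subset M_2\subset\cdots$ satisfies
$$
N'\cap M_n=\{1,e_1,\dots,e_{n-1}\}''\qquad(\forall n\geq1).
$$
In particular, $N'\cap R=\C$ and the principal graph is $A_\infty$.
\end{theorem}
{\it Proof.} Put $\delta=\lambda^{1/2}\geq41$. By Proposition \ref{TL}, the graph
$\Gamma_\delta$ and the family ${\cal F}$ satisfy the hypothesis of Theorem
\ref{criterion}.\eop

\begin{remark}
a) It follows that ${\cal C}(R)$ contains transcendental numbers, and that the
indices of irreducible hyperfinite subfactors obey no arithmetic restriction above
$1681$.

b) The bound comes only from the $24+12$ loops used in Section 3, and a more
economical use of them should lower it. However, the construction needs loops at
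every vertex, and we see no way of bringing it close to the index $4$. The
description of ${\cal C}(R)$ just above $4$ (see \cite{P2}) is not addressed by
this method.
\end{remark}


\begin{thebibliography}{99}

\bibitem{Ba} T.~Banica.
\newblock Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$,
\newblock {\em C. R. Acad. Sci. Paris S\'er. I}, {\bf 322} (1996), 241--244.

\bibitem{Bi} D.~Bisch.
\newblock An example of an irreducible subfactor of the hyperfinite II$_1$ factor
with rational, noninteger index,
\newblock {\em J. Reine Angew. Math.}, {\bf 455} (1994), 21--34.

\bibitem{BC} D.~Bisch and J.~C\'aceres.
\newblock New hyperfinite subfactors with infinite depth,
\newblock {\em Preprint} (2025).

\bibitem{Ch} A.~Chirvasitu.
\newblock Residually finite quantum group algebras,
\newblock {\em J. Funct. Analysis}, {\bf 268} (2015), 3508--3533.

\bibitem{CM} R.~Coifman and Y.~Meyer.
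\newblock Remarques sur l'analyse de Fourier \`a fen\^etre,
\newblock {\em C. R. Acad. Sci. Paris S\'er. I}, {\bf 312} (1991), 259--261.

\bibitem{Co} A.~Connes.
\newblock Classification of injective factors,
\newblock {\em Ann. of Math.}, {\bf 104} (1976), 73--115.

\bibitem{DT} K.~De~Commer and T.~Timmermann.
\newblock Partial compact quantum groups,
\newblock {\em J. Algebra}, {\bf 438} (2015), 283--324.

\bibitem{FM} J.~Feldman and C.C.~Moore.
\newblock Ergodic equivalence relations, cohomology, and von Neumann algebras II,
\newblock {\em Trans. Amer. Math. Soc.}, {\bf 234} (1977), 325--359.

\bibitem{GHJ} F.M.~Goodman, P.~de~la~Harpe and V.F.R.~Jones.
\newblock {\em Coxeter graphs and towers of algebras}, MSRI Publ. 14,
\newblock Springer-Verlag, 1989.

\bibitem{Hal} P.R.~Halmos.
\newblock Normal dilations and extensions of operators,
\newblock {\em Summa Brasil. Math.}, {\bf 2} (1950), 125--134.

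\bibitem{Hay} T.~Hayashi.
\newblock Compact quantum groups of face type,
\newblock {\em Publ. Res. Inst. Math. Sci.}, {\bf 32} (1996), 351--369.

\bibitem{J} V.F.R.~Jones.
\newblock Index for subfactors,
\newblock {\em Invent. Math.}, {\bf 72} (1983), 1--25.

\bibitem{NV1} D.~Nikshych and L.~Vainerman.
\newblock Algebraic versions of a finite-dimensional quantum groupoid,
\newblock in {\em Hopf algebras and quantum groups (Brussels, 1998)}, Lecture Notes
in Pure and Appl. Math. {\bf 209}, Dekker, 2000.

\bibitem{NV2} D.~Nikshych and L.~Vainerman.
\newblock A characterization of depth 2 subfactors of II$_1$ factors,
\newblock {\em J. Funct. Analysis}, {\bf 171} (2000), 278--307.

\bibitem{NV3} D.~Nikshych and L.~Vainerman.
\newblock A Galois correspondence for II$_1$ factors and quantum groupoids,
\newblock {\em J. Funct. Analysis}, {\bf 178} (2000), 113--142.

\bibitem{O} A.~Ocneanu.
\newblock Quantized groups, string algebras and Galois theory for algebras,
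\newblock in {\em Operator algebras and applications, Vol. 2}, London Math. Soc.
Lecture Note Ser. {\bf 136} (1988), 119--172.

\bibitem{PP} M.~Pimsner and S.~Popa.
\newblock Iterating the basic construction,
\newblock {\em Trans. Amer. Math. Soc.}, {\bf 310} (1988), 127--133.

\bibitem{P1} S.~Popa.
\newblock Markov traces on universal Jones algebras and subfactors of finite index,
\newblock {\em Invent. Math.}, {\bf 111} (1993), 375--405.

\bibitem{P2} S.~Popa.
\newblock $W^*$-representations of subfactors and restrictions on the Jones index,
\newblock {\em Enseign. Math.}, {\bf 69} (2023), 149--215.

\bibitem{Sch} J.K.~Schou.
\newblock {\em Commuting squares and index for subfactors},
\newblock Ph.D. thesis, Odense University, 1990.

\bibitem{SS} A.M.~Sinclair and R.R.~Smith.
\newblock {\em Finite von Neumann algebras and masas},
\newblock Cambridge University Press, 2008.

\bibitem{V} S.~Vaes.
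\newblock Strictly outer actions of groups and quantum groups,
\newblock {\em J. Reine Angew. Math.}, {\bf 578} (2005), 147--184.

\bibitem{W} H.~Wenzl.
\newblock Hecke algebras of type $A_n$ and subfactors,
\newblock {\em Invent. Math.}, {\bf 92} (1988), 349--383.

\end{thebibliography}
\end{document}
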